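\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\kk}{\Bbbk}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\tS}{\widetilde{S}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OGr}{OGr}
\DeclareMathOperator{\LGr}{LGr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
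\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Bl}{Bl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{renumerate}{\begin{enumerate}[label={\textup{(\roman*)}}]}{\end{enumerate}}
\newenvironment{aenumerate}{\begin{enumerate}[label={\textup{(\alph*)}}]}{\end{enumerate}}

\title{Mukai models of Brill--Noether general varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective variety with canonical curve sections of genus $g\in\{6,7,8,9,10,12\}$ and a du Val surface section has a Mukai model if and only if its curve sections are Brill--Noether general. This holds in every dimension and every characteristic. In characteristic zero it gives the models announced by Mukai for Brill--Noether general K3 surfaces and Fano threefolds of these genera. It also extends the theorem of Bayer, Kuznetsov, and Macr\`i from factorial terminal to Gorenstein canonical singularities, under a necessary and sufficient condition on Weil divisors.
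\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bayer, Kuznetsov, and Macr\`i proved in \cite[Theorem~1.1]{BKM} that, in characteristic zero, a factorial terminal prime Fano variety of coindex~$3$ and genus $g\ge 7$ is a cone over a linear section of a Mukai variety, with one additional quadratic equation when $g=6$. In this paper we determine exactly which varieties with a K3 surface section have such a description. We make no assumption on the class group, on the singularities in codimension at least three, or on the characteristic.

Throughout, $\kk$ is an algebraically closed field and $g\in\{6,7,8,9,10,12\}$. The {\sf Mukai varieties} are:
\begin{itemize}
\item $\rM_6=\Gr(2,5)$, $\rM_7=\OGr_+(5,10)$, $\rM_8=\Gr(2,6)$, and $\rM_9=\LGr(3,6)$;
\item $\rM_{10}\subset\Gr(2,7)$, the variety of planes $U$ with $\sigma(U,U,-)=0$, where $\sigma$ is a $3$-form in the open $\GL_7$-orbit (the adjoint variety of type $\mathrm{G}_2$);
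\item $\rM_{12}\subset\Gr(3,7)$, the scheme of subspaces isotropic for a net of $2$-forms all of whose nonzero members have rank~$6$.
\end{itemize}
The last one depends on the net and can be singular (Remark~\ref{rem:singular}). We write $\rM_g\subset\P(W)$ for the spinor embedding if $g=7$ and for the Pl\"ucker embedding otherwise. The dimensions, and the factorizations $g=rs$ that we use for $g\ge8$, are as follows:
\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
g&6&7&8&9&10&12\\ \hline
n_g=\dim\rM_g&6&10&8&6&5&3\\ \hline
\dim\P(W)&9&15&14&13&13&13\\ \hline
(r,s)&&&(2,4)&(3,3)&(2,5)&(3,4)\\ \hline
\end{array}
\]

A {\sf variety of genus $g$} is an integral subscheme $X\subset\P(W_X)=\P^{n+g-2}$ of dimension $n\ge 1$ such that some intersection $C=X\cap\P^{g-1}$ is a smooth canonically embedded curve of genus~$g$. Any such $C$ is called a {\sf curve section}. A curve is {\sf Brill--Noether general} if $h^0(\xi)\,h^1(\xi)\le g$ for all line bundles $\xi$ on it.

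\begin{definition}
A {\sf Mukai model} of a variety $X$ of genus $g$ consists of a \emph{smooth} Mukai variety $\rM_g\subset\P(W)$ and a linear map $\phi\colon W_X\to W$ such that the homogeneous ideal $I_X$ is generated by $\phi^*I_{\rM_g}$ if $g\ge7$, and by $\phi^*I_{\rM_6}$ and one more quadric if $g=6$.
\end{definition}

So for $g\ge7$ the variety $X$ is the cone with (possibly empty) vertex $\P(\Ker\phi)$ over the dimensionally transverse intersection $\rM_g\cap\P(\Ima\phi)$, and for $g=6$ it is a quadric section of this cone. Two models are {\sf isomorphic} if they differ by a linear isomorphism $W\to W'$ that identifies the Mukai varieties. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a variety of genus $g\in\{6,7,8,9,10,12\}$ and dimension $n\ge2$ over an algebraically closed field of any characteristic. Assume that some intersection $X\cap\P^g$ is a surface with at most du Val singularities. The following are equivalent:
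\begin{renumerate}
\item $X$ has a Mukai model;
\item some curve section of $X$ is Brill--Noether general;
\item every curve section of $X$ is Brill--Noether general.
\end{renumerate}
The Mukai model is unique up to isomorphism.
\end{theorem}

In characteristic zero the criterion can be stated without curves. Following Mukai \cite[Definition~3.8]{Muk02}, a smooth K3 surface with a nef and big class $H$ of square $2g-2$ is {\sf Brill--Noether general} if $h^0(A)\,h^0(B)\le g$ whenever $H\sim A+B$ with $A,B$ effective and nonzero. For a K3 surface with du Val singularities the condition is imposed on the minimal resolution.

\begin{theorem}\label{thm:k3}
In characteristic zero, a polarized K3 surface $(S,H)$ of genus $g$ with at most du Val singularities is Brill--Noether general if and only if $H$ is very ample and $S\subset\P^g$ has a Mukai model.
\end{theorem}

\begin{theorem}\label{thm:fano}
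Assume $\operatorname{char}\kk=0$. Let $X$ be a Fano variety of dimension $n\ge3$ with at most canonical singularities, and let $H$ be a Cartier divisor with $-K_X\sim(n-2)H$ and $H^n=2g-2$. The following are equivalent:
\begin{renumerate}
\item $H$ is very ample and $X\subset\P^{n+g-2}$ has a Mukai model;
\item some $n-2$ members of $|H|$ intersect in a Brill--Noether general K3 surface with at most du Val singularities;
\item $h^0(A)\,h^0(B)\le g$ whenever $H\sim A+B$ for Weil divisors with $h^0(A),h^0(B)\ge2$.
\end{renumerate}
If these conditions hold and $g\ge7$, the base of the cone has dimension at least~$3$. In particular, if $n=3$ then $X=\rM_g\cap\P^{g+1}$, and if also $g=12$ then $X$ is smooth.
\end{theorem}

Condition (iii) is empty when $H$ is not a sum of two movable Weil divisors. This is so when $X$ is factorial with $\Pic(X)=\ZZ\cdot H$, which includes the case treated in~\cite{BKM}. In any characteristic, condition (ii) of Theorem~\ref{thm:main} holds if $X$ is normal, $\Cl(X)=\ZZ\cdot H$, and $g\ne7$ (Proposition~\ref{prop:bn}).

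We deduce these theorems from a statement about curves. For $g=8,9$ it is contained in the work of Mukai \cite{Muk93,Muk10}; the cases $g=10,12$ are the new ones.

\begin{theorem}\label{thm:curves}
A smooth canonical curve $C$ of genus $g\in\{8,9,10,12\}$, in any characteristic, has a Mukai model if and only if it is Brill--Noether general and carries a semistable bundle $E$ of rank $r$ with $\det E\cong\omega_C$ and $h^0(E)\ge r+s$. The bundle and the model are then unique.
\end{theorem}

\subsection{Outline of the proof}

For $g\ge 7$ there are three steps. Genus~$6$ is handled separately, by lifting syzygies.

\subsubsection*{Step 1: curves}
The bundle $E$ maps $C$ to $\Gr(r,r+s)$. The argument of \cite{BKM} rests on the fact that a prime K3 surface lies in no Schubert divisor, and this always fails for curves. We prove two weaker properties (Corollary~\ref{cor:schubert}): a Schubert divisor containing $C$ is smooth along $C$, and such divisors do not move in a rational family. Together with stability, the second property puts $C$ in a smooth Mukai variety. The first bounds the tangent spaces of the linear section spanned by~$C$. For $g=9,10$, a failure of transversality would then produce a vector bundle on $C$ whose degree is not an integer. For $g=7$ this step is a theorem of Mukai~\cite{Muk95}.

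\subsubsection*{Step 2: K3 surfaces}
We deform $S$ to a surface whose model is known: a prime K3 surface in characteristic zero, and a lift to characteristic zero otherwise. By Step~1 the model of a curve section $C$ specializes. If the model of the surface had a pole, its leading coefficient would lie in the embedded tangent spaces of $\rM_g$ at all points of $C$. Lemma~\ref{lem:tangent} shows that there is no such vector.

\subsubsection*{Step 3: higher dimensions}
The general surface sections through a fixed curve $C$ have models that extend the unique model of~$C$. Polarizing the quadratic equations and using Lemma~\ref{lem:tangent} again, we find that these models are restrictions of one linear map. No vector bundle has to be extended to~$X$, so the singularities of $X$ in codimension at least three play no role.

\subsection{History}

The classification of smooth prime Fano varieties of coindex~$3$ was announced by Mukai in~\cite{Muk89}. In \cite[Theorems~4.7, 5.5, 6.5, and Proposition~7.8]{Muk02} he announced versions for Brill--Noether general K3 surfaces and Gorenstein Fano threefolds, and for canonical Fano threefolds without a movable decomposition. So Theorem~\ref{thm:k3}, and much of the three-dimensional case of Theorem~\ref{thm:fano}, are his predictions.

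Complete proofs for prime K3 surfaces and factorial terminal Fano varieties were given in \cite{BKM1,BKM}. The result \cite[Theorem~1.3]{BKM} on prime K3 surfaces is an input to our Step~2. Brill--Noether general K3 surfaces, nonfactorial varieties, canonical singularities, and positive characteristic are listed as open in \cite[Section~1.3]{BKM}. Since then Kanemitsu and Tanaka \cite{KT} have completed the case of smooth prime Fano threefolds in positive characteristic, using Tanaka's proof \cite{Tan} that their curve sections are Brill--Noether general. Haburcak \cite{Hab} (for $g\le19$) and Shatova \cite{Sha} proved that smooth hyperplane sections of a Brill--Noether general K3 surface are Brill--Noether general. Shatova suggested applying this to Mukai models, as we do in Section~\ref{ss:fano}.

Several ideas are borrowed. The use of singular Schubert divisors to bound tangent spaces comes from \cite[Lemma~3.7]{BKM}. The bundles on curves are those of Mukai \cite{Muk93,Muk10}, and their study as extensions goes back to Voisin \cite{Voi}; see also \cite{BKM1}. Proposition~\ref{prop:bn} runs the argument of Lazarsfeld \cite{Laz} on the generic surface through a curve, as Tanaka does in~\cite{Tan}.

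\subsection{Open questions}

We do not know whether the du Val assumption in Theorem~\ref{thm:main} can always be dropped; for $g=6$ it is not used. Theorems~\ref{thm:k3} and~\ref{thm:fano} are proved only in characteristic zero. Finally, as in \cite[Theorem~1.1]{BKM}, the genus is assumed to lie in the list above, and we do not prove a genus bound for canonical singularities.

\subsection{Conventions}

We write $\P(W)$ for the space of lines in $W$ and $I_2(X)$ for the space of quadrics through~$X$. The polar form of a quadric $q$ is $b_q(v,w)=q(v+w)-q(v)-q(w)$. For $p\in M\subset\P(W)$ we denote by $\widehat T_pM\subset W$ the affine tangent space. All intersections are scheme-theoretic.

\section{Preliminaries}

In this section we collect facts about linear sections and Mukai varieties, with proofs that are valid in every characteristic.

\subsection{Linear sections}

\begin{lemma}\label{lem:acm}
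Let $X$ be a variety of genus $g$, and let $C$ be a curve section cut out by linear forms $x=(x_1,\dots,x_{n-1})$. Then $X$ is arithmetically Cohen--Macaulay, $x$ is a regular sequence in its coordinate ring, and $I_X/(x)I_X=I_C$. In particular $I_2(X)\cong I_2(C)$. Every surface $S=X\cap\P^g$ has $\omega_S\cong\cO_S$ and $\rH^1(\cO_S(m))=0$ for all~$m$.
\end{lemma}

\begin{proof}
General linear sections of $X$ of positive dimension are integral, and a canonical curve is projectively normal by Noether's theorem. Let $Y$ be integral with an arithmetically Cohen--Macaulay hyperplane section $Y'$ of positive dimension. The maps $\rH^1(\mathcal I_Y(m-1))\to\rH^1(\mathcal I_Y(m))$ are surjective, and these groups vanish for $m\le0$, hence for all $m$. So the coordinate ring of $Y'$ is the quotient of that of $Y$ by a nonzerodivisor, and $Y$ is arithmetically Cohen--Macaulay. By induction so is $X$. The other assertions follow, the one on $\omega_S$ by adjunction for graded rings.
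\end{proof}

Thus a Mukai model of $X$ restricts to a Mukai model of each curve section. For $g\ge 7$, the lemma applied to $\rM_g$ shows that a Mukai model of a canonical curve is the same as a linear embedding $W_C\hookrightarrow W$ with $C=\rM_g\cap\P(W_C)$. The next lemma is a variant of \cite[Proposition~6.8]{BKM}.

\begin{lemma}\label{lem:nakayama}
Let $X$ be a variety of genus $g\ge7$, and let $\phi\colon W_X\to W$ send the affine cone over $X$ into the affine cone over a smooth $\rM_g$. If $\phi$ restricts to a Mukai model of a curve section, then it is a Mukai model of $X$.
\end{lemma}

\begin{proof}
The elements of $\phi^*I_{\rM_g}$ lie in $I_X$ and generate $I_C=I_X/(x)I_X$. Apply Nakayama's lemma.
\end{proof}

\subsection{Brill--Noether property}

\begin{proposition}\label{prop:bn}
Let $Y$ be a normal variety of genus $g\ne7$ and dimension $n\ge2$. If the degree of every Weil divisor on $Y$ is divisible by $2g-2$, then every curve section $C$ is Brill--Noether general.
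\end{proposition}

\begin{proof}
Let $S$ be the generic fiber of $\Bl_CY\to\P^{n-2}$. It is a normal surface section of $Y$ over $K=\kk(\P^{n-2})$, smooth along $C_K$. A curve on $S$ is either $C_K$, or comes from the strict transform of a prime divisor $D\subset Y$ and has degree $\deg D-(2g-2)\operatorname{mult}_CD$. So all curves on $S$ have degree divisible by $2g-2$.

Suppose $a=h^0(\xi)$ and $b=h^1(\xi)$ satisfy $ab>g$. Removing base points, we may assume that $\xi$ is globally generated. Define a vector bundle $F$ on $S$ by
\[
0\to F\to\rH^0(\xi)\otimes\cO_S\to\xi_K\to0 .
\]
Then $h^0(F)=h^1(F)=0$, $h^2(F)=a+b$, and $\chi(F,F)=2ab-(2g-2)$. A reflexive subsheaf of a trivial bundle has negative degree unless it is trivial. Hence every nonzero subsheaf of $F$ has degree at most $-(2g-2)=\deg F$, and $F$ is slope stable. So $\End F$ is a division algebra over $K$, and by Serre duality its dimension $d$ satisfies
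\[
d\ge ab-g+1\ge2 .
\]
This algebra acts on the fiber of $F$ at a $K$-point of $C_K$, on $\rH^2(F)$, and on the cohomology of $F|_{C_K}$. Therefore $d$ divides $a$, $b$, and $2g-2$. If $d\ge4$, then $g\ge d^2-d+1\ge13$. If $d=3$, then $ab=9$ and $g=7$. If $d=2$, then $g+1=ab$ is divisible by $4$, so again $g=7$.
\end{proof}

\subsection{Mukai varieties of genus 8, 9, 10, or 12}\label{ss:mukai}

Let $V$ be a vector space of dimension $r+s$. On $\Gr=\Gr(r,V^\vee)\subset\P(\wedge^rV^\vee)$ we have the tautological sequence
\[
0\to\cA\to V\otimes\cO\to\cE\to0,\qquad \operatorname{rk}\cE=r,\quad \operatorname{rk}\cA=s .
\]
The hyperplanes tangent to $\Gr$ at a point $p$ form the space
\[
\cH_p=(\wedge^2\cA_p)\wedge(\wedge^{r-2}V)\subset\wedge^rV,
\]
and these spaces are the fibers of a vector bundle $\cH$.

For $g=9$ and $g=12$, a Mukai variety is the zero locus of a space $N\subset\wedge^2V$ of sections of $\wedge^2\cE$, of dimension $1$ and $3$ respectively, whose nonzero elements have rank~$6$. We put $L=N\wedge V\subset\wedge^3V$. For $g=10$ it is the zero locus of a line $N=\kk\sigma\subset\wedge^3V$ of sections of $\cA(1)$, and $L\subset\wedge^2V$ is the space of contractions of $\sigma$ with elements of $V^\vee$. For $g=8$ we put $N=L=0$. In all cases $W=L^\perp\subset\wedge^rV^\vee$.

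\begin{lemma}\label{lem:forms}
Let $\dim V=7$ and $0\ne\sigma\in\wedge^3V$. If $\sigma$ is in the open orbit, its contraction with any nonzero covector has rank at least~$4$. Otherwise its contractions include a rational curve in $\Gr(2,V)$. Every pencil in $\wedge^3V$ has a member outside the open orbit.
\end{lemma}

\begin{proof}
Write $ijk$ for $x_i\wedge x_j\wedge x_k$. By \cite{CH}, in any characteristic the open orbit contains $123+456+147+257+367$, and the other nonzero orbits are represented by
\begin{gather*}
123,\quad123+145,\quad123+456,\quad123+145+167,\quad123+456+147,\\
126+135+234,\quad125+136+147+234,\quad146+157+245+367 .
\end{gather*}
The form in the open orbit is fixed by the torus $\operatorname{diag}(t_1,t_2,t_3,t_1^{-1},t_2^{-1},t_3^{-1},1)$, $t_1t_2t_3=1$, whose weights are distinct. The locus in $\P(V^\vee)$ where the contraction has rank at most $2$ is closed and torus invariant. It contains no coordinate point, so it is empty.

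For the first five of the other forms, contraction with $\langle x_2^*,x_3^*\rangle$ gives a line in $\Gr(2,V)$. For the next two use $\langle x_5^*,x_6^*\rangle$. For the last one, $\langle x_1^*,x_2^*,x_3^*\rangle$ gives a plane in $\P(\wedge^2\langle x_4,\dots,x_7\rangle)$, which meets the Pl\"ucker quadric in a conic.

In characteristic zero the complement of the open orbit is a hypersurface. In positive characteristic, lift the pencil to characteristic zero and specialize a member that has a contraction of rank~$2$.
\end{proof}

\begin{lemma}\label{lem:mukai}
Let $M$ be a Mukai variety of genus $g\ge8$. If $g=12$, assume that it is a smooth threefold. Then:
\begin{aenumerate}
\item $M=\Gr\cap\,\P(W)$ and $\dim W=n_g+g-1$;
\item $M$ is smooth and irreducible of dimension $n_g$ and degree $2g-2$, with $\omega_M\cong\cO_M(2-n_g)$, and the degree of every divisor on $M$ is divisible by $2g-2$;
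\item $L$ contains no nonzero decomposable vector.
\end{aenumerate}
\end{lemma}

\begin{proof}
For $g=9$ and $0\ne x\in V$, the generator $\sigma$ of $N$ has rank $4$ modulo $x$. So $\sigma\wedge x$ is nonzero and not decomposable, which gives (c) and $\dim W$. For $g=10$ use Lemma~\ref{lem:forms}. For $g=12$ use Proposition~\ref{prop:m12}, whose proof relies only on (b). The ideal sheaf of $M$ is the image of $N\otimes\cE(-1)$ if $r=3$, and of $N\otimes\cA^\vee(-1)$ if $g=10$. Since $\cE$ and $\cA^\vee$ are generated by $V$ and $V^\vee$, this proves (a).

In (b), smoothness needs a proof only for $g=10$. If the differential of $\sigma$ is not surjective at a zero $U\subset V^\vee$, there is $v\notin U$ with $\sigma(U,v,-)=0$. The contractions of $\sigma$ with $U'=U+\kk v$ then lie in $\wedge^2(U'^\perp)\cong\wedge^2\kk^4$. One of them has rank at most $2$, contrary to Lemma~\ref{lem:forms}.

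The canonical class is given by adjunction and the degree by Schubert calculus \cite[Lemma~A.1]{BKM}. In characteristic zero $M$ is connected with $b_2=1$. Indeed, it is homogeneous for $g\le10$, and the smooth $\rM_{12}$ form a connected family containing the prime Fano threefolds of genus $12$ \cite[Theorem~1.1]{BKM}. Lifting $N$ gives the same in any characteristic. So divisors modulo numerical equivalence form a cyclic group. The hyperplane class generates it, because $2g-2$ is not divisible by a nontrivial $n_g$-th power.
\end{proof}

\section{Gushel embeddings for curves}\label{sec:curves}

In this section we prove Theorem~\ref{thm:curves}. Until the last proof, $C$ is a Brill--Noether general curve of genus $g=rs\in\{8,9,10,12\}$.

\subsection{Mukai bundles and Schubert divisors}

By Riemann--Roch, a line bundle on $C$ with at least $m$ sections has degree at least
\[
\delta(m)=g-1+m-\lfloor g/m\rfloor .
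\]
The function $\delta$ is strictly increasing, $\delta(2)\ge5$, and $\delta(r)+\delta(s)=2g-2$. We will also use the observation of Paranjape and Ramanan \cite{PR}: if $G$ is a bundle of rank $2$ with $h^0(G)\ge m$, and no line subbundle of $G$ has two sections, then
\begin{equation}\label{eq:pr}
\deg G\ge\delta(2m-3).
\end{equation}
Indeed, the kernel of $\wedge^2\kk^m\to\rH^0(\det G)$ misses $\Gr(2,m)$, which has dimension $2m-4$.

\begin{definition}
A {\sf Mukai bundle} on $C$ is a semistable bundle $E$ of rank $r$ with $\det E\cong\omega_C$ and $h^0(E)\ge r+s$.
\end{definition}

For a bundle $E$ of rank $r$ and a subspace $V\subset\rH^0(E)$, consider the condition:
\begin{itemize}
\item[$(*)$] a subsheaf of rank $r-1$ contains at most $r$ independent sections from $V$, and if $r=3$, a subsheaf of rank $1$ contains at most one.
\end{itemize}

\begin{lemma}\label{lem:star}
A Mukai bundle $E$ satisfies $(*)$ with $V=\rH^0(E)$.
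\end{lemma}

\begin{proof}
Let $r=2$ and let $\xi\subset E$ be a line subbundle. Then $h^0(\xi)\le h^1(\xi)$ by semistability, and $h^0(\xi)+h^1(\xi)\ge s+2$ because $E/\xi\cong\omega_C\otimes\xi^{-1}$. If $h^0(\xi)\ge3$, then $h^0(\xi)h^1(\xi)\ge3(s-1)>g$, which is impossible.

Let $g=9$. Line subbundles have degree at most $5<\delta(2)$, and subbundles of rank $2$ have degree at most $10<\delta(5)$. Now use \eqref{eq:pr}.

Let $g=12$, so that $\delta(2)=7$, $\delta(3)=10$, $\delta(5)=14$, and $\delta(7)=17$. Subbundles of rank $1$ and $2$ have degree at most $7$ and $14$. A subbundle of rank $2$ and degree $14$ has at least $5$ sections, because its quotient has degree $8$ and at most $2$ sections.

Suppose a line subbundle $\xi$ has two sections. Then $\deg\xi=7$ and $h^0(\xi)=2$. The bundle $E/\xi$ has degree $15$ and at least $5$ sections, so by \eqref{eq:pr} it has a line subbundle $\xi'$ with two sections. Semistability forces $\deg\xi'=7$. The preimage of $\xi'$ in $E$ then has degree $14$ and at most $4$ sections, a contradiction. Finally, a subbundle of rank $2$ with at least $4$ sections would have degree $14$ and exactly $4$ sections by \eqref{eq:pr}, the same contradiction.
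\end{proof}

We call an $r$-dimensional subspace $R\subset V$ {\sf degenerate} if it generates a subsheaf of rank less than $r$. Equivalently, $\wedge^rR$ lies in the kernel of
\[
\lambda\colon\wedge^rV\to\rH^0(\det E).
\]

\begin{lemma}\label{lem:sequence}
Let $E$ have rank $r$ and determinant $\omega_C$, and let $V\subset\rH^0(E)$ be a subspace of dimension $r+s$ satisfying $(*)$. Then $E$ is stable and globally generated, and $V=\rH^0(E)$. Degenerate subspaces exist, and each of them gives an exact sequence
\begin{equation}\label{eq:four}
0\to\xi^{-1}\to R\otimes\cO_C\to E\to\eta\to0,
\end{equation}
where $\xi$ and $\eta$ are globally generated line bundles of degrees $\delta(r)$ and $\delta(s)$, with $\rH^0(\xi)=R^\vee$ and $\rH^0(\eta)=V/R$.
\end{lemma}

\begin{proof}
A degenerate $R$ exists because $\dim\Gr(r,V)=g=h^0(\omega_C)$. By $(*)$ it generates a subsheaf $F$ of rank $r-1$. Put $\xi=\det F$, and let $\eta$ be the quotient of $E$ by the saturation of $F$. By $(*)$ the maps $R^\vee\cong\wedge^{r-1}R\to\rH^0(\xi)$ and $V/R\to\rH^0(\eta)$ are injective. Hence
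\[
2g-2\ge\deg\xi+\deg\eta\ge\delta(r)+\delta(s)=2g-2 .
\]
So $F$ is saturated and both degrees are minimal. This gives \eqref{eq:four} with the stated properties, and shows that $V$ generates $E$.

By $(*)$, a quotient line bundle of $E$ has degree at least $\delta(s)>(2g-2)/r$. If $r=3$, a quotient bundle of rank $2$ has at least $s+2$ sections. By \eqref{eq:pr} its degree is at least $\min\{\delta(2)+\delta(s),\delta(2s+1)\}$, which is $14$ for $g=9$ and $19$ for $g=12$. So $E$ is stable. Now Lemma~\ref{lem:star} gives $h^0(F)=r$, hence $h^0(E)=r+s$.
\end{proof}

From now on $E$ is a Mukai bundle and $V=\rH^0(E)$. By the two lemmas $\dim V=r+s$, and $E$ defines the {\sf Gushel morphism} $\gamma\colon C\to\Gr$. We keep the notation $\cA$ and $\cH$ for the pullbacks, so that $\cA_p=\rH^0(E(-p))$. The map $\lambda$ restricts to maps
\[
\nu_p\colon\cH_p\to\rH^0(\omega_C(-2p))\cong\kk^{g-2},
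\]
which form a morphism $\nu$ of vector bundles on $C$. Degenerate subspaces correspond to Schubert divisors containing $\gamma(C)$. The Schubert divisors singular at $\gamma(p)$ are parameterized by
\[
Z_p=\{R\in\Gr(r,V)\mid\dim(R\cap\cA_p)\ge2\}\subset\P(\cH_p),\qquad\dim Z_p=g-4 .
\]

\begin{corollary}\label{cor:schubert}
For a Mukai bundle the following hold.
\begin{aenumerate}
\item No point of $Z_p$ is degenerate. Hence $\operatorname{rk}\nu_p\ge g-3$ for all $p\in C$.
\item The morphism $\gamma$ is a closed embedding.
\item The locus of degenerate subspaces in $\Gr(r,V)$ contains no rational curve.
\end{aenumerate}
\end{corollary}

\begin{proof}
(a) The middle map in \eqref{eq:four} has corank $1$ at every point. So $\P(\Ker\nu_p)$ misses $Z_p$.

(b) Otherwise $\rH^0(E(-p-q))=\cA_p$ for some points $p,q$, possibly equal. Then $\nu_p$ takes values in $\rH^0(\omega_C(-2p-2q))$. This space has dimension $g-4$ because $\delta(2)\ge5$, contrary to (a).

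(c) Let $\cR\subset V\otimes\cO_{\P^1}$ be a subbundle of degree $-h<0$ with degenerate fibers. On $C\times\P^1$ the sequences \eqref{eq:four} combine into
\[
0\to\xi^{-1}\boxtimes\cO(-a)\to\cO_C\boxtimes\cR\to E\boxtimes\cO\to\eta\boxtimes\cO(b)\to0 .
\]
Determinants give $h=a+b$. The isomorphisms $\cR^\vee\cong\rH^0(\xi)\otimes\cO(a)$ and $V/\cR\cong\rH^0(\eta)\otimes\cO(b)$ give $h=ra=sb$. This is impossible, since $\frac1r+\frac1s<1$.
\end{proof}

We identify $C$ with $\gamma(C)$.

\subsection{Containment in a Mukai variety}

\begin{proposition}\label{prop:containment}
The curve $C$ lies in a unique Mukai variety $M\subset\Gr$, and $M$ is smooth. For $g\ge 9$, the space $N$ defining $M$ consists of all the forms of the relevant degree that vanish on~$C$.
\end{proposition}

\begin{proof}
For $g=8$ there is nothing to prove.

Let $r=3$ and $N=\Ker(\wedge^2V\to\rH^0(\wedge^2E))$. Serre duality and Riemann--Roch give $h^0(\wedge^2E)=h^1(E)=4s+2$. So $\dim N\ge1$ for $g=9$, and $\dim N\ge3$ for $g=12$. By $(*)$, the space $N$ has no element of rank $2$. If it had an element $x_1\wedge x_2+x_3\wedge x_4$ of rank $4$, all triple products of the $x_i$ would vanish in $\det E$. These four sections would lie in a subsheaf of rank $2$, contrary to $(*)$. The forms of rank at most $4$ have codimension $1$ and $3$ respectively, so $\dim N$ is exactly $1$ and $3$, and $N$ defines a Mukai variety. Since $L\subset\Ker\lambda$, smoothness for $g=12$ follows from Corollary~\ref{cor:schubert}(c) and Proposition~\ref{prop:m12}.

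Let $g=10$ and $N=\Ker(\wedge^3V\to\rH^0(\cA\otimes\omega_C))$. We have $h^0(\cA\otimes\omega_C)=27+h^0(\cA^\vee)$. By \eqref{eq:four}, the bundle $\cA^\vee$ is an extension of $\xi$ by $P^\vee$, where $P=\Ker(\rH^0(\eta)\otimes\cO_C\to\eta)$. Three times in succession, subtract from $\eta$ a point together with the resulting base divisor. This gives nonzero effective divisors $D_1,D_2,D_3$ and a filtration of $P^\vee$ with factors $\cO_C(D_i)$ and $\eta'=\eta(-\sum D_i)$, where $h^0(\eta')=2$. Since $\deg\eta=12$ and $\deg\eta'\ge\delta(2)=6$, we have $\deg D_i\le4$ and $h^0(D_i)=1$. So $h^0(\cA^\vee)\le7$, and $N\ne0$ because $\dim\wedge^3V=35$.

The contractions of any element of $N$ lie in $\Ker\lambda$. By Corollary~\ref{cor:schubert}(c) and Lemma~\ref{lem:forms}, all nonzero elements of $N$ lie in the open orbit, and hence $\dim N=1$.
\end{proof}

\subsection{Transversality}

\begin{lemma}\label{lem:nu}
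If $g\le10$, then $\nu_p$ is surjective for general $p\in C$.
\end{lemma}

\begin{proof}
Otherwise $\nu$ has constant rank $g-3$ by Corollary~\ref{cor:schubert}(a).

Let $g=8$. Then $\cK=\Ker\nu$ is a line subbundle of $\wedge^2\cA$ consisting of bivectors of rank $4$. The Pfaffian gives $\cK^{2}\cong\det\cA$, so $\deg\cK=-7$. The line $\cK_p\subset\wedge^2V$ determines $\cA_p$, hence $p$. So the sections of $\cK^{-1}$ separate points, and $h^0(\cK^{-1})\ge3$. This contradicts $\delta(3)=8$.

Let $g\in\{9,10\}$. Put $\cG=\cH/\Ker\nu$, a bundle of rank $g-3$, and
\[
\cZ=\{(p,R)\mid R\in Z_p\}\subset C\times\Gr(r,V),\qquad\dim\cZ=g-3 .
\]
Let $\cR$ be the tautological subbundle on $\Gr(r,V)$ and $h$ the Pl\"ucker class. By Corollary~\ref{cor:schubert}(a) the composition $\wedge^r\cR\to\cH\to\cG$ vanishes nowhere on $\cZ$. Therefore
\begin{equation}\label{eq:chern}
0=\int_{\cZ}c_{g-3}(\cG(h))=\int_{\cZ}h^{g-3}+\deg\cG\cdot\deg Z_p .
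\end{equation}
The scheme $\cZ$ is the locus where $\cR\to E$ has corank at least $2$, and it has the expected codimension~$4$. In terms of the Schubert classes of $\Gr(r,V)$, we have $c(E-\cR)=(1+K_C)(1+\sigma_1+\sigma_2+\cdots)$. The Thom--Porteous formula gives
\[
[\cZ]=(c_2^2-c_1c_3)(E-\cR)=\sigma_{2,2}+K_C\cdot\sigma_{2,1}.
\]
So \eqref{eq:chern} reads
\[
\deg\cG=-(2g-2)\,\frac{\deg\sigma_{2,1}}{\deg\sigma_{2,2}} .
\]
These two degrees count standard tableaux of the complementary shapes. For $g=9$ the shapes are $(3,2,1)$ and $(3,1,1)$, with $16$ and $6$ tableaux. For $g=10$ they are $(4,3)$ and $(3,3)$, with $14$ and $5$. Neither $16\cdot16/6$ nor $18\cdot14/5$ is an integer.
\end{proof}

\begin{proposition}\label{prop:transverse}
The map $\lambda$ is surjective, and $C=M\cap\P^{g-1}$, where $\P^{g-1}$ is the span of $C$.
\end{proposition}

\begin{proof}
Let $g\le10$. By Lemma~\ref{lem:nu} the image of $\lambda$ contains $\rH^0(\omega_C(-2p))$ for general $p$. Two such spaces meet in dimension $g-4$, so $\lambda$ is surjective. The same lemma says that $\Gr\cap\,\P^{g-1}=M\cap\P^{g-1}$ has a one-dimensional tangent space at a general point of $C$. Hence the equations of $\P^{g-1}\subset\P(W)$ give a generically surjective map
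\[
\cO_C(-1)^{\oplus(n_g-1)}\to\cN^\vee_{C/M}.
\]
By Lemma~\ref{lem:mukai}(b) these bundles have the same rank and degree, so the map is an isomorphism. Thus $C$ is a connected component of the scheme $M\cap\P^{g-1}$. This scheme is cut out in $M$ by $n_g-1$ hyperplanes, so it is connected \cite{FH}.

Let $g=12$. Consider the conormal sequence
\[
0\to N\otimes E\to\cN^\vee_{C/\Gr}(1)\to\cN^\vee_{C/M}(1)\to0 .
\]
We claim that taking differentials gives an injection
\begin{equation}\label{eq:d}
(\Ker\lambda)/L\hookrightarrow\rH^0(\cN^\vee_{C/M}(1)).
\end{equation}
Let $y\in\Ker\lambda$ map to zero. The differentials of the elements of $L$ fill $N\otimes V=\rH^0(N\otimes E)$. So after subtracting an element of $L$, we have $y\in\cH_p$ for all $p\in C$. Then every contraction of $y$ vanishes in $\wedge^2E$, hence lies in $N$. A nonzero trivector with at most three independent contractions is decomposable, and then its contractions have rank $2$. So $y=0$, which proves the claim.

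The source of \eqref{eq:d} has dimension at least $14-12=2$. Let $y_1,y_2$ be independent elements of it. By the claim they are independent on $M$. Hyperplane sections of $M$ are integral by Lemma~\ref{lem:mukai}(b), so $y_1=y_2=0$ is a Cohen--Macaulay curve of degree $22$ in $M$. It contains $C$, hence equals $C$. Now $\cN^\vee_{C/M}(1)\cong\cO_C^{\oplus2}$, so \eqref{eq:d} gives $\dim(\Ker\lambda)/L=2$, and $\lambda$ is surjective.
\end{proof}

In particular $\nu_p$ is surjective for every $p\in C$, in all four genera.

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
Any two Mukai bundles $E,E'$ on $C$ are isomorphic.
\end{proposition}

\begin{proof}
Fix a sequence \eqref{eq:four} for $E$, and put $F=(\rH^0(\xi)^\vee\otimes\cO_C)/\xi^{-1}$. Then $\rH^0(F)=R$ and $\rH^0(F^\vee)=0$. An endomorphism of $F$ lifts to $R\otimes\cO_C$ and acts on $\xi^{-1}$ by a scalar. As the fibers of $\xi^{-1}$ span $R$, the bundle $F$ is simple.

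We first show that $E'$ is also an extension of $\eta$ by $F$. Tensoring $0\to F^\vee\to R^\vee\otimes\cO_C\to\xi\to0$ with $E'$ gives $h^0(F^\vee\otimes E')+h^0(\xi\otimes E')\ge r(r+s)$. On the other hand, $\chi(\xi\otimes E')=r(r+s)-2$ and $h^1(\xi\otimes E')=\dim\Hom(E',\eta)$. So there is a nonzero map $F\to E'$ or $E'\to\eta$.
\begin{itemize}
\item A nonzero map $F\to E'$ is injective. Otherwise $r=3$ and its image is a nontrivial globally generated line bundle, contrary to $(*)$. By Lemma~\ref{lem:sequence} the cokernel is $\eta$.
\item A nonzero map $E'\to\eta$ is surjective on sections by $(*)$, hence surjective. Its kernel has $r$ sections, so it is $F$ by Lemma~\ref{lem:sequence}.
\end{itemize}

Suppose $E\not\cong E'$. Their classes span a pencil in $\Ext^1(\eta,F)$, on which the connecting map $\rH^0(\eta)\to\rH^1(F)$ vanishes. On $C\times\P^1$ we get an extension
\[
0\to F\boxtimes\cO(1)\to\mathbb E\to\eta\boxtimes\cO\to0
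\]
whose fibers $\mathbb E_t$ are nonsplit and have $r+s$ sections. The general fiber is semistable.

In fact every $\mathbb E_t$ is semistable. By Langton's theorem \cite{Lan}, the generic fiber extends over $\cO_{\P^1,t}$ to a bundle $\mathbb E'$ with semistable special fiber, which is then a Mukai bundle. Rescale the generic map to $\eta$ so that it extends to $\mathbb E'$ and is nonzero on the special fiber. By the above it is surjective, and both fibers of its kernel are isomorphic to $F$. Since $F$ is simple, the kernel is the constant family. The extension classes of $\mathbb E$ and $\mathbb E'$ are generically proportional and both are nonzero at $t$. So they differ by a unit, and $\mathbb E_t\cong\mathbb E'_t$.

We can therefore perform our constructions over $\P^1$. The spaces $\rH^0(\mathbb E_t)$ form a bundle $\cV\cong\cO(1)^{\oplus r}\oplus\cO^{\oplus s}$, and the spaces $N$ form a vector bundle by Proposition~\ref{prop:containment}. Fix $p\in C$ and restrict to $\{p\}\times\P^1$. There $\deg\mathbb E_p=r-1$ and $\deg\cA_p=1$, and we have a surjection
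\[
\nu_p\colon\cH_p\to\cO(r-1)^{\oplus(g-2)}.
\]
If $r=2$ then $\cH_p=\wedge^2\cA_p$, and if $r=3$ then $\cH_p$ is an extension of $\wedge^2\cA_p\otimes\mathbb E_p$ by $\wedge^3\cA_p$. The kernel of $\nu_p$ contains $N\wedge\cA_p\cong N\otimes\cA_p$ if $r=3$, and the contractions $N\otimes\mathbb E_p^\vee$ if $g=10$. Comparing ranks, we see that these inclusions are equalities. We obtain the following table.
\[
\begin{array}{|c|c|c|c|c|}
\hline
g&8&9&10&12\\ \hline
\deg\cH_p&3&13&4&24\\ \hline
\deg\cH_p-(g-2)(r-1)&-3&-1&-4&4\\ \hline
\deg\Ker\nu_p&0&3\deg N+1&2\deg N-1&4\deg N+3\\ \hline
\end{array}
\]
The last two rows must agree, and this is impossible in every column.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:curves}}]
A Mukai bundle on a Brill--Noether general curve gives a model by Propositions~\ref{prop:containment} and~\ref{prop:transverse}.

Conversely, let $C=M\cap\P(W_C)$ be a model. Then $C$ is Brill--Noether general by Lemma~\ref{lem:mukai}(b) and Proposition~\ref{prop:bn}. Put $E=\cE|_C$ and fix $p\in C$. By transversality $W=W_C+\widehat T_pM$, so an element of $\cH_p$ that vanishes on $C$ lies in $L$. By Lemma~\ref{lem:mukai}(c), no $R\in Z_p$ is degenerate on $C$. But each of the following would give such an $R$:
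\begin{itemize}
\item a nonzero element of $V$ that vanishes on $C$ (add a second vector of $\cA_p$, and complete arbitrarily);
\item if $r=3$, a plane in $V$ that generates a sheaf of rank $1$ (it meets $\cA_p$; add another vector of~$\cA_p$);
\item an $(r+1)$-dimensional subspace of $V$ that generates a sheaf of rank less than $r$ (it contains a plane of $\cA_p$; take $R$ in between).
\end{itemize}
So $V\subset\rH^0(E)$ and $(*)$ holds. By Lemma~\ref{lem:sequence}, $E$ is a Mukai bundle with $V=\rH^0(E)$, and the given model is the one defined by $E$. Uniqueness follows from Propositions~\ref{prop:containment} and~\ref{prop:unique}.
\end{proof}

\section{K3 surfaces}

In this section $g\ge7$. We construct Mukai models of surfaces by specialization.

\subsection{Genus 7 and tangent spaces}

A curve of genus $7$ with a $g^2_6$ also has a $g^1_4$, so it is Brill--Noether general if and only if it has no $g^1_4$. In place of Section~\ref{sec:curves} we use the following result, which holds in every characteristic.

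\begin{theorem}[Mukai \cite{Muk95}]\label{thm:g7}
A canonical curve $C$ of genus $7$ has a Mukai model if and only if it has no $g^1_4$. In this case the kernel of $\Sym^2I_2(C)\to\rH^0(\Sym^2(\cN^\vee_{C/\P^6}(2)))$ is spanned by a nondegenerate quadratic form, and the model is the map to $\OGr_+(5,I_2(C)^\vee)$ defined by $\cN^\vee_{C/\P^6}(2)$. In particular the model is unique.
\end{theorem}

\begin{lemma}\label{lem:tangent}
If $C=M\cap\P(W_C)$ is a Mukai model of a curve of genus $g\ge7$, then $\bigcap_{p\in C}\widehat T_pM=0$.
\end{lemma}

\begin{proof}
Suppose $w\ne0$ lies in the intersection.

Let $g\ge8$. Then $w\in\wedge^rV^\vee$ annihilates every $\cH_p$. Put $w'=w$ if $r=2$, and let $w'$ be a nonzero contraction of $w$ if $r=3$. This is a $2$-form on $V$ for which every $\cA_p$, $p\in C$, is isotropic. Let $2k$ be its rank and $V'$ its kernel. Then $\dim(V'\cap\cA_p)\ge s-k$, so $V'$ has dimension $r+s-2k$ and generates a subsheaf of rank at most $r-k$. By $(*)$ this is possible only if $k=r=s=3$, that is, $V'=0$. But a contraction of a $3$-form has a nonzero kernel.

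Let $g=7$. We use the following standard facts \cite[Section~1]{Muk95}. The variety $M$ is the zero locus of a quadratic map $q\colon W\to\kk^{10}$, and the image of $b_q(p,-)$ is the isotropic subspace $U_p$ represented by $p\in M$. The subspaces containing a given isotropic vector form a quadric $Q^6\subset\P^7$. The intersection of $M$ with $\P(\widehat T_pM)=\P^{10}$ is a cone over $\Gr(2,5)$, of dimension~$7$.

For $p\in C$, choose an arc $p+tw+t^2w_2+\cdots$ in the affine cone over $M$. Then $q(w)=-b_q(p,w_2)\in U_p$. If $q(w)\ne0$, then $C\subset Q^6$, so $\P(W_C)$ lies in the span of $Q^6$ and meets $M$ in dimension at least $5$. If $q(w)=0$, then $w$ is a point of $M$, and $b_q(w,W_C)=0$ gives $W_C\subset\widehat T_wM$. So $\P(W_C)$ meets $M$ in dimension at least $3$. Both cases are absurd.
\end{proof}

\subsection{Specialization}

\begin{proposition}\label{prop:specialization}
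Let $\fo$ be a complete discrete valuation ring with residue field $\kk$, and let $\cS\subset\P(\cW_S)=\P^g_\fo$ be flat over $\fo$. Assume that the special fiber $S$ is a surface of genus $g\ge7$ with a Brill--Noether general curve section $C$. If the geometric generic fiber has a Mukai model, then so does $S$.
\end{proposition}

\begin{proof}
After a finite extension, the model $\phi\colon\cW_S\otimes K\to W_K$ is defined over the fraction field $K$ of $\fo$. Lift $C$ to a hyperplane section $\cC\subset\P(\cW_C)$ of $\cS$; it is smooth over $\fo$.

We first extend the model of $\cC_K$ over $\fo$. If $g\ge8$, it is given by a Mukai bundle. By Langton's theorem this extends to a bundle on $\cC$ with semistable special fiber, which is a Mukai bundle on $C$. Its sections form a lattice in $V_K$, whose reduction is the full space of sections on $C$ by Lemma~\ref{lem:sequence}. The reduction of the saturated lattice in $N_K$ vanishes on $C$, so it is the space $N$ of Proposition~\ref{prop:containment}. If $g=7$, use the lattice $I_2(\cC)$ and the conormal bundle of $\cC$. Rescale the quadratic form so that its reduction is nonzero; this reduction is then the form in Theorem~\ref{thm:g7}. In both cases we get a lattice $\cW\subset W_K$ and a smooth family $\cM\subset\P(\cW)$ of Mukai varieties, cut out by Pl\"ucker or spinor quadrics. After rescaling $\phi$, we have $\phi(\cW_C)\subset\cW$, and the reduction of $\phi|_{\cW_C}$ is the model $C\subset M$.

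By Lemma~\ref{lem:acm} and base change, restriction is an isomorphism $I_2(\cS)\to I_2(\cC)$ of free $\fo$-modules. For $q\in I_2(\cM)$, the quadric $\phi^*q\in I_2(\cS)\otimes K$ restricts to an element of $I_2(\cC)$. So $\phi^*q$ has coefficients in $\fo$. In particular,
\[
b_q(\phi(x),\phi(c))\in\fo\qquad\text{for all $x\in\cW_S$, $c\in\cW_C$, $q\in I_2(\cM)$.}
\]
Let $t$ be a uniformizer. Suppose $\phi(x)=t^{-m}w$, where $m>0$ and $w\in\cW$ has nonzero reduction $\bar w$. Then $b_{\bar q}(\bar w,W_C)=0$ for all $q$, so $\bar w\in\widehat T_pM$ for all $p\in C$. This contradicts Lemma~\ref{lem:tangent}.

Hence $\phi(\cW_S)\subset\cW$. The reduction of $\phi$ pulls the quadrics defining $M$ back to quadrics through $S$, so it is a Mukai model by Lemma~\ref{lem:nakayama}.
\end{proof}

\begin{corollary}\label{cor:surfaces}
A surface $S$ of genus $g\ge7$ with at most du Val singularities and a Brill--Noether general curve section has a Mukai model.
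\end{corollary}

\begin{proof}
By Lemma~\ref{lem:acm} the minimal resolution $\tS$ is a K3 surface, and $\rH^1(\tS,\cO(mH))=0$ for all $m$. So for any formal deformation of $(\tS,H)$ over $\fo$, the section ring is a flat deformation of the coordinate ring of $S$. It defines a flat family $\cS\subset\P^g_\fo$.

Let $\operatorname{char}\kk=0$. A Mukai model is a point of a scheme of finite type, so we may assume $\kk=\CC$. The class $H$ is primitive. Otherwise $H\sim mA$ with $(g,m)=(9,2)$ or $(10,3)$, and $h^0(A)h^0(H-A)$ is $16$ or $18$; restricting $A$ to the curve section would contradict Brill--Noether generality. The polarized K3 surfaces of Picard rank at least $2$ form a countable union of divisors in moduli. So we can choose a deformation over $\CC[[t]]$ whose geometric generic fiber has Picard group $\ZZ\cdot H$. By \cite[Theorem~1.3]{BKM} this fiber is a transverse linear section of a Mukai variety. For $g=12$ it lies in no Schubert divisor \cite[Lemma~3.6]{BKM}, so the Mukai variety is smooth by Proposition~\ref{prop:m12}. Now apply Proposition~\ref{prop:specialization}.

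Let $\operatorname{char}\kk>0$. By Deligne's theorem \cite{Del}, the pair $(\tS,H)$ has a formal lift to a finite extension $\fo$ of the ring of Witt vectors. Du Val singularities and Brill--Noether generality are open conditions. So the geometric generic fiber of $\cS$ has a Mukai model by the previous paragraph, and Proposition~\ref{prop:specialization} applies again.
\end{proof}

\section{Fano varieties}

In Sections~\ref{ss:g6} and~\ref{ss:higher} we finish the proof of Theorem~\ref{thm:main}. In Section~\ref{ss:fano} we deduce Theorems~\ref{thm:k3} and~\ref{thm:fano}.

\subsection{Genus 6}\label{ss:g6}

\begin{proposition}\label{prop:g6}
A variety $X$ of genus $6$ with a Brill--Noether general curve section $C$ has a unique Mukai model.
\end{proposition}

\begin{proof}
The curve $C$ is neither trigonal nor a plane quintic. Hence $I_C=J+(q)$, where $q$ is a quadric and $J$ is generated by the Pfaffians $f=(f_1,\dots,f_5)^T$ of an alternating $5\times5$ matrix $A$ of linear forms. Indeed, by \cite[Section~6]{Sch}, on the cubic scroll of a $g^1_4$, with ruling $\Pi$, the curve is a complete intersection of divisors of classes $2H-\Pi$ and $2H$. If the scroll is defined by the minors of a $2\times 3$ matrix with rows $u,v$, the first divisor gives two quadrics $\sum l_ju_j$ and $\sum l_jv_j$, and together with the minors these are Pfaffians. The ideal $J$ is Gorenstein of codimension~$3$, and its syzygies are generated by $Af=0$ \cite{BE}.

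Choose a splitting $W_X=W_C\oplus\kk^{n-1}$, with coordinates $x$ on the second summand. By Lemma~\ref{lem:acm} the generators and their syzygies lift to $X$:
\[
\tilde A\tilde f+\mu\,\tilde q=0,
\]
where $\mu$ is a column of linear forms in $x$. We claim that $\mu=0$. The coefficient of one variable $x_i$ has the form $Af'+A'f+\mu_iq=0$ with $\mu_i\in\kk^5$. Multiplying by $f^T$ gives $(f^T\mu_i)\,q\in J^2$. So the quadric $f^T\mu_i$ is singular along the surface defined by $J$, and in particular along $C$. Since $C$ spans $\P^5$, all its partial derivatives vanish. It is therefore the square of a linear form, and it vanishes on $C$, so it is zero. Thus $\mu_i=0$.

Hence all syzygies of $J$ lift to the ideal $(\tilde f)$, which is therefore Gorenstein of codimension~$3$ with the same Betti numbers. By \cite{BE} it is generated by the Pfaffians of an alternating matrix of linear forms on $W_X$. This matrix is a Mukai model.

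In any model, the linear syzygies among the six quadrics are the rows of the matrix. So the span of the Pfaffians is determined by $X$. After a change of basis, two models are matrices $B$ and $gB$, with $g\in\GL_5$, that have the same Pfaffian column $\tilde f$ up to a scalar. Then $g^T\tilde f$ lies in the kernel of $B$, which is generically spanned by $\tilde f$. So $g$ is a scalar.
\end{proof}

\subsection{Higher dimensions}\label{ss:higher}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Assume (i). Then every curve section has a Mukai model, so it is Brill--Noether general. For $g\ge7$ this follows from Theorems~\ref{thm:curves} and~\ref{thm:g7}. For $g=6$ the curve is an intersection of quadrics, hence neither trigonal nor a plane quintic. Thus (i) implies (iii), and (iii) obviously implies (ii).

Assume (ii). By Proposition~\ref{prop:g6} we may take $g\ge7$. Let $C$ be a general curve section. It is Brill--Noether general, and for general $x\in W_X$ the surface $S_x=X\cap\P(W_C+\kk x)$ has at most du Val singularities. By Corollary~\ref{cor:surfaces} it has a Mukai model. The model $C=M\cap\P(W_C)\subset\P(W)$ is unique, so we may assume that the model of $S_x$ is the identity on $W_C$. Let $w(x)\in W$ be the image of $x$.

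For $q\in I_2(M)$, let $\tilde q\in I_2(X)$ be the unique quadric with the same restriction to $W_C$ (Lemma~\ref{lem:acm}). By the same uniqueness on $S_x$, the model of $S_x$ pulls $q$ back to the restriction of $\tilde q$. That is, for general $x$,
\begin{equation}\label{eq:polar}
b_q(w(x),c)=b_{\tilde q}(x,c)\quad\text{for all $c\in W_C$},\qquad\qquad q(w(x))=\tilde q(x).
\end{equation}
The polar forms define linear maps
\[
\beta\colon W\to(I_2(M)\otimes W_C)^\vee,\qquad\beta_X\colon W_X\to(I_2(M)\otimes W_C)^\vee .
\]
Since $M$ is cut out by quadrics, $\beta$ is injective by Lemma~\ref{lem:tangent}. By the first equation in \eqref{eq:polar}, $\beta_X(x)$ lies in the image of $\beta$ for general $x$, hence for all $x$. So $\phi=\beta^{-1}\circ\beta_X$ is a well defined linear map. It is the identity on $W_C$, and $\phi(x)=w(x)$ for general $x$. The second equation gives $\phi^*q=\tilde q$, so $\phi$ is a Mukai model by Lemma~\ref{lem:nakayama}.

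Any model of $X$ is isomorphic to one that is the identity on $W_C$. Such a model satisfies $\beta\circ\phi=\beta_X$, which proves uniqueness.
\end{proof}

\subsection{Canonical singularities}\label{ss:fano}

Now $\operatorname{char}\kk=0$. We recall two results of Saint-Donat \cite{SD} about a polarized K3 surface $(S,H)$ with du Val singularities. First, either $H$ is very ample and $S$ is projectively normal, or $|H|$ maps $S$ onto a variety of minimal degree $e\in\{g-1,g\}$ in $\P^g$. As $e\ge5$, this variety is a rational normal scroll. Its ruling gives a decomposition $H\sim A+B$ with
\begin{equation}\label{eq:scroll}
h^0(A)\ge2,\qquad h^0(B)\ge e,\qquad 2e>g .
\end{equation}
Second, if a divisor on the resolution $\tS$ has $a\ge2$ sections, then the general member of its moving part is either an irreducible curve of square $2a-4$, or is equivalent to $(a-1)\Gamma$ for an elliptic curve $\Gamma$.

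\begin{proof}[Proof of Theorem~\textup{\ref{thm:k3}}]
If $S$ is Brill--Noether general, then $H$ is very ample by \eqref{eq:scroll}. By \cite[Theorem~1]{Hab} or \cite[Theorem~1.5]{Sha}, every smooth curve in $|H|$ is then Brill--Noether general, and Theorem~\ref{thm:main} gives a model. Conversely, if $S$ has a model, a curve section $C$ is Brill--Noether general. If $H\sim A+B$ with $A,B$ effective and nonzero, the sections of $A$ and $B$ restrict injectively to $C$. So $h^0(A)h^0(B)\le g$.
\end{proof}

\begin{lemma}\label{lem:decomposition}
If $H$ is very ample on $S$ and $S$ is not Brill--Noether general, there is a decomposition $H\sim A+B$ on $\tS$, with $a=h^0(A)\ge2$, $b=h^0(B)\ge2$, and $ab>g$, such that $A$ is an irreducible curve and the moving part of $|B|$ has an irreducible general member.
\end{lemma}

\begin{proof}
Moving curves on $\tS$ have degree at least $3$. Suppose there is an elliptic curve $A$ of degree $d\le(g+1)/2$. Then $B=H-A$ has $b\ge g+1-d$, so $2b>g$. If the moving part of $|B|$ were reducible, we would get $2g-2-d\ge3(g-d)$, that is, $2d\ge g+2$.

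So assume that all elliptic curves have degree at least $g/2+1$. Take a decomposition with $ab>g$. Then $a,b\ge2$ because $|H|$ is base point free, and we may assume that $|A|$ has no fixed part. Suppose one of the moving parts, say that of $|A|$, is $(a-1)\Gamma$ with $a\ge3$; the argument for $|B|$ is the same. If $a\ge4$, then $B\cdot H\le g/2-5<3$, which is absurd. If $a=3$, then $B\cdot H\le g-4$ and $b>g/3\ge2$. By degree the moving part of $|B|$ is irreducible, and the Hodge index theorem gives $(g-4)^2\ge(2b-4)(2g-2)$. This fails for each of our values of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:fano}}]
By Kawamata--Viehweg vanishing the section ring of $H$ is Cohen--Macaulay. So the section ring of any surface $S$ cut out by $n-2$ members of $|H|$ is its quotient by a regular sequence of elements of degree one. In particular, if $S$ is a du Val K3 surface on which $H$ is very ample, then $H$ embeds $X$ as a variety of genus $g$. Theorems~\ref{thm:main} and~\ref{thm:k3} now show that (i) and (ii) are equivalent. They imply (iii), by restriction to a general curve section.

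Assume (iii). A failure of (iii) amounts to an $a\times b$ matrix of sections of $H$ of rank one, with $a,b\ge 2$ and $ab>g$, whose first row and first column each have independent entries. This is a condition of finite type, so we may assume $\kk=\CC$. Let
\[
X=X_0\supset X_1\supset\dots\supset X_{n-2}=S
\]
be cut out by very general members of $|H|$. By \cite{Mel,Amb} each $X_i$ has canonical singularities, so $S$ is a du Val K3 surface. If $H|_S$ were not very ample, the image of $X$ under $|H|$ would have a general linear section of minimal degree $e$. It would then be a scroll of degree $e$, and \eqref{eq:scroll} would hold on $X$, contrary to (iii). So $H$ is very ample.

By the Lefschetz theorems of Ravindra and Srinivas, $\Cl(X)\to\Cl(S)$ is an isomorphism. We use \cite[Theorem~1]{RS06} in dimension at least $4$, and \cite[Theorem~1]{RS09} for the threefold, on which $K+H\sim 0$ is globally generated. The group $\Cl(X)$ is countable. So we may assume that each divisorial sheaf $\cO_X(D)$ restricts to a reflexive sheaf on each $X_i$, and that $h^0(S,D|_S)$ takes its generic value among surface sections.

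Suppose $S$ is not Brill--Noether general, and take $A,B$ as in Lemma~\ref{lem:decomposition}. Let $\bar A\subset S$ be the image of $A$, and let $D\in\Cl(X)$ restrict to it. Since $\bar A$ is an integral curve, its ideal sheaf satisfies $\rH^1(\cO_S(-\bar A-mH))=0$ for all $m\ge0$. Consider the sequences
\[
0\to\cO_{X_i}(-D-(m+1)H)\to\cO_{X_i}(-D-mH)\to\cO_{X_{i+1}}(-D-mH)\to0 .
\]
The groups $\rH^1(\cO_{X_i}(-D-mH))$ vanish for $m\gg0$ by reflexivity. By descending induction on $i$ and $m$, they vanish for all $m\ge0$. Taking $m=-1$ now gives
\[
\rH^0(X,H-D)\cong\rH^0(S,H-\bar A)=\rH^0(\tS,B).
\]

Let $D'$ be a general member of the moving part of $|H-D|$, so that $h^0(D')=b$. It is a prime divisor, because its restriction to $S$ is irreducible. The class $H-D'-D$ is effective, so $h^0(S,H-D')\ge a$, and the same holds on a general surface section. Thus, for a general $\P^g$, the curve $D'\cap\P^g$ lies in $a$ independent hyperplanes of $\P^g$. A general linear section of an integral variety spans the corresponding section of its span. So $D'$ lies in $a$ independent hyperplanes, and $h^0(H-D')\,h^0(D')\ge ab>g$. This contradicts (iii) and proves (ii).

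Finally, let $g\ge7$ and suppose $X$ is a cone with nonempty vertex over a base of dimension $n_0$. The blowup of the vertex has discrepancy $n_0-3$ (see the proof of \cite[Lemma~6.4]{BKM}), so $n_0\ge3$.
\end{proof}

\appendix
\section{Mukai varieties of genus 12}

Here $\dim V=7$, and $N\subset\wedge^2V$ is a net whose nonzero members have rank $6$. We use the notation of Section~\ref{ss:mukai}. The equivalence of (a) and (b) below should be compared with the smoothness criterion announced in \cite[Theorem~5.4]{Muk02}. Condition (c) is the one we can check on a curve.

\begin{proposition}\label{prop:m12}
The map $N\otimes V\to\wedge^3V$ is injective, and the following are equivalent:
\begin{aenumerate}
\item the zero locus $M\subset\Gr(3,V^\vee)$ of $N$ is a smooth threefold;
\item $\P(L)\cap\Gr(3,V)$ is empty;
\item $\P(L)\cap\Gr(3,V)$ contains no rational curve.
\end{aenumerate}
\end{proposition}

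\begin{proof}
Note first that no pencil in $N$ lies in $\wedge^2V_6$ for a hyperplane $V_6\subset V$, since its Pfaffian would have a zero.

Suppose $\sum_{i\le m}x_i\wedge\sigma_i=0$ with independent $x_i\in V$ and independent $\sigma_i\in N$. Put $V'=\langle x_1,\dots,x_m\rangle$. Multiplying by all but one of the $x_i$ shows that each $\sigma_i$ lies in $V'\wedge V$, so it has rank at most $2m$. Hence $m=3$, and $N$ gives a net of $3\times4$ matrices in $V'\otimes V/V'$. One of them has rank at most $2$. The corresponding form is supported on a $5$-dimensional subspace, a contradiction. This proves injectivity.

\smallskip
(a)$\Rightarrow$(b). We begin as in \cite[Appendix~B]{BKM}. On $\P(N)$ there is an exact sequence
\[
0\to\cO(-4)\to V^\vee\otimes\cO(-1)\to V\otimes\cO\to\cO(3)\to0 .
\]
It shows that $V\to\rH^0(\cO(3))$ is injective, which means that the kernels of the forms in $N$ span $V^\vee$. If $v$ spans such a kernel, its orthogonal $U_5$ with respect to $N$ has dimension $5$. The three induced hyperplane sections of $\Gr(2,U_5/v)$ meet, so $v$ lies in a subspace parameterized by $M$. Hence these subspaces span $V^\vee$, and $V\to\rH^0(\cE|_M)$ is injective. A vector lying in all of them would be in the kernel of every form in $N$, so $\Hom(\cE|_M,\cO_M)=0$.

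Suppose $\wedge^3R\subset L$. Then $R$ generates a subsheaf $G\subset\cE|_M$ of rank at most $2$ with three sections, so $G$ is not trivial. The torsion free quotient of $(\cE|_M)/G$ is not trivial either. Both sheaves are globally generated, so both have positive degree. The degrees add up to at most $22$, contrary to Lemma~\ref{lem:mukai}(b).

\smallskip
The implication (b)$\Rightarrow$(c) is obvious.

\smallskip
(c)$\Rightarrow$(a). Suppose (a) fails at $p\in M$, and put $A=\cA_p$. Then the codifferential $N\otimes\cE_p\to\wedge^2\cE_p\otimes A$ kills a tensor $\sum_{i\le m}\sigma_i\otimes x_i$ with $m\ge1$. Here $\sigma_1,\sigma_2,\sigma_3$ is a basis of $N$, and $x_1,x_2,x_3\in V$ lift a basis of $\cE_p$. Write
\begin{equation}\label{eq:net}
\sigma_i=\sum_{j=1}^3x_j\wedge a_{ij}+b_i,\qquad a_{ij}\in A,\quad b_i\in\wedge^2A .
\end{equation}
The condition is $\sum_{i\le m}\sum_jx_i\wedge x_j\wedge a_{ij}=0$. If $m=1$, then $a_{12}=a_{13}=0$ and $\sigma_1$ has rank at most $4$. If $m=2$, then $a_{13}=a_{23}=0$ and $\sigma_1,\sigma_2$ lie in some $\wedge^2V_6$. So $m=3$ and $a_{ij}=a_{ji}$.

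The data \eqref{eq:net} with symmetric $(a_{ij})$ form an affine space. Over the open subset where $N\otimes V\to\wedge^3V$ is injective, the schemes $\P(L)\cap\Gr(3,V)$ form a projective family. Rational curves specialize to unions of rational curves, so it suffices to find one for general data. A general $\P^3$ of symmetric $3\times3$ matrices is spanned by four general points of the Veronese surface. So we may assume that
\[
a_{ij}=\sum_{\alpha=1}^4l_{\alpha i}\,l_{\alpha j}\,e_\alpha ,
\]
where $(e_\alpha)$ is a basis of $A$ and the vectors $l_\alpha\in\kk^3$ are general. Write $b=(b_i)\in\kk^3\otimes\wedge^2A$ as $\sum_{\alpha<\beta}b_{\alpha\beta}\otimes e_\alpha\wedge e_\beta$.

Replacing $x_j$ by $x_j'=x_j+\sum_\alpha c_{\alpha j}e_\alpha$, with $c_\alpha\in\kk^3$, preserves the $a_{ij}$ and changes $b_{\alpha\beta}$ by
\[
(c_\beta\cdot l_\alpha)\,l_\alpha-(c_\alpha\cdot l_\beta)\,l_\beta .
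\]
Any three of the $l_\alpha$ are independent, so the twelve coefficients here are arbitrary. Thus each $b_{\alpha\beta}$ can be changed by any element of $\langle l_\alpha,l_\beta\rangle$. For $u\in\kk^3$ outside these six planes we can therefore arrange that $b=u\otimes\omega(u)$, where
\[
\omega(u)=\sum_{\alpha<\beta}\frac{\det(l_\alpha,l_\beta,b_{\alpha\beta})}{\det(l_\alpha,l_\beta,u)}\;e_\alpha\wedge e_\beta .
\]
By the symmetry of $(a_{ij})$, the space $L$ then contains
\[
\sum_ix_i'\wedge\sigma_i=\Big(\sum_iu_ix_i'\Big)\wedge\omega(u).
\]

This vector is decomposable when the Pfaffian of $\omega(u)$ vanishes. The Pfaffian has the form $\sum_{k=1}^3\beta_k/q_k(u)$, where $\beta_k\ne0$ and $q_1,q_2,q_3$ are the singular members of the pencil of conics through the four points $l_\alpha$. Its numerator $\beta_1q_2q_3+\beta_2q_1q_3+\beta_3q_1q_2$ is a product of two conics of this pencil. It is divisible by no $q_k$, so both conics are smooth. Letting $u$ run over one of them, we get a rational map from $\P^1$ to $\P(L)\cap\Gr(3,V)$. It is not constant, because the subspace corresponding to $u$ projects to the line spanned by $\sum u_ix_i$ in $V/A$. This contradicts (c).
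\end{proof}

\begin{remark}\label{rem:singular}
The rank condition on $N$ does not imply smoothness. For the general data above,
\[
\sum_it_i\sigma_i=\sum_\alpha(t\cdot l_\alpha)\Big(\sum_jl_{\alpha j}x_j\Big)\wedge e_\alpha+\sum_it_ib_i .
\]
This form has rank $6$ if at most one of the numbers $t\cdot l_\alpha$ vanishes. If $t\cdot l_\alpha=t\cdot l_\beta=0$, it has rank $6$ because $t\cdot b_{\alpha\beta}\ne0$. So these nets define singular Mukai varieties of genus $12$.
\end{remark}

\begin{thebibliography}{Muk02}

\bibitem[Amb]{Amb} F. Ambro, \emph{Ladders on Fano varieties}, J. Math. Sci. 94 (1999), 1126--1135.

\bibitem[BKM1]{BKM1} A. Bayer, A. Kuznetsov, E. Macr\`i, \emph{Mukai bundles on Fano threefolds}, Compos. Math. 162 (2026), 59--99.

\bibitem[BKM2]{BKM} A. Bayer, A. Kuznetsov, E. Macr\`i, \emph{Mukai models of Fano varieties}, J. Reine Angew. Math. 836 (2026), 111--162. Numbering as in arXiv:2501.16157.

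\bibitem[BE]{BE} D. Buchsbaum, D. Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977), 447--485.

\bibitem[CH]{CH} A. Cohen, A. Helminck, \emph{Trilinear alternating forms on a vector space of dimension 7}, Comm. Algebra 16 (1988), 1--25.

\bibitem[Del]{Del} P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868, Springer, 1981, 58--79.

\bibitem[FH]{FH} W. Fulton, J. Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979), 159--166.

\bibitem[Hab]{Hab} R. Haburcak, \emph{Curves on Brill--Noether special K3 surfaces}, arXiv:2306.11664.

\bibitem[KT]{KT} A. Kanemitsu, H. Tanaka, \emph{Prime Fano threefolds in positive characteristic}, arXiv:2608.21263.

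\bibitem[Lan]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975), 88--110.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986), 299--307.

\bibitem[Mel]{Mel} M. Mella, \emph{Existence of good divisors on Mukai varieties}, J. Algebraic Geom. 8 (1999), 197--206.

\bibitem[Muk89]{Muk89} S. Mukai, \emph{Biregular classification of Fano 3-folds and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. USA 86 (1989), 3000--3002.

\bibitem[Muk93]{Muk93} S. Mukai, \emph{Curves and Grassmannians}, in: Algebraic geometry and related topics (Inchon, 1992), Int. Press, 1993, 19--40.

\bibitem[Muk95]{Muk95} S. Mukai, \emph{Curves and symmetric spaces, I}, Amer. J. Math. 117 (1995), 1627--1644.

\bibitem[Muk02]{Muk02} S. Mukai, \emph{New developments in the theory of Fano threefolds: vector bundle method and moduli problems}, Sugaku Expositions 15 (2002), 125--150.

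\bibitem[Muk10]{Muk10} S. Mukai, \emph{Curves and symmetric spaces, II}, Ann. of Math. 172 (2010), 1539--1558.

\bibitem[PR]{PR} K. Paranjape, S. Ramanan, \emph{On the canonical ring of a curve}, in: Algebraic geometry and commutative algebra, Vol.~II, Kinokuniya, 1988, 503--516.

\bibitem[RS06]{RS06} G. V. Ravindra, V. Srinivas, \emph{The Grothendieck--Lefschetz theorem for normal projective varieties}, J. Algebraic Geom. 15 (2006), 563--590.

\bibitem[RS09]{RS09} G. V. Ravindra, V. Srinivas, \emph{The Noether--Lefschetz theorem for the divisor class group}, J. Algebra 322 (2009), 3373--3391.

\bibitem[SD]{SD} B. Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. 96 (1974), 602--639.

\bibitem[Sch]{Sch} F.-O. Schreyer, \emph{Syzygies of canonical curves and special linear series}, Math. Ann. 275 (1986), 105--137.

\bibitem[Sha]{Sha} I. Shatova, \emph{Brill--Noether generality of curves and K3 surfaces}, arXiv:2601.14709.

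\bibitem[Tan]{Tan} H. Tanaka, \emph{Mukai bundles and Brill--Noether generality for prime Fano threefolds in positive characteristic}, arXiv:2608.21260.

\bibitem[Voi]{Voi} C. Voisin, \emph{Sur l'application de Wahl des courbes satisfaisant la condition de Brill--Noether--Petri}, Acta Math. 168 (1992), 249--272.

\end{thebibliography}

\end{document}
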